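# The asymptotic number of orders in a number field and of subrings of $\mathbb Z^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula for the number of subrings of index at most $X$ in $\mathbb Z^n$, and in the ring of integers of any number field of degree $n$, for every $n\ge 6$. Even the exponent of growth was previously known only for $n\le5$. We also find the abscissa of convergence of every local subring zeta function. The proof converts the count into an inequality for log discrepancies. The Kollár–Shokurov connectedness theorem reduces this inequality to families of subrings that are symmetric in the $n$ coordinates, and for these a uniform position argument gives the sharp bound.

## 1. Introduction

Rings are commutative, and subrings contain $1$.

Picavet and Picavet-L'Hermitte [PP] determine when the extension $R\subseteq R^n$ has finitely many intermediate rings. They give the number of such rings when $R$ is a field, and when $n=2$ and $R$ is an Artinian local principal ideal ring. They also show that finiteness fails for $n\ge3$ if such an $R$ is infinite and not a field [PP, Proposition 4.1]. So subalgebras of $R^n$ move in families.

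For the rings $R=\mathbb Z/m$, counting the intermediate rings amounts to counting the subrings of finite index in $\mathbb Z^n$. This is the split case of the problem of counting orders in a number field. We solve both problems asymptotically by finding the largest families.

An *order of rank $n$* is a ring $\mathcal O$ that is free of rank $n\ge2$ over $\mathbb Z$ and has nonzero discriminant. Let $f_{\mathcal O}(m)$ be the number of its subrings of index $m$, and put
$$F_{\mathcal O}(X)=\sum_{m\le X}f_{\mathcal O}(m),\qquad \zeta_{\mathcal O}(s)=\sum_{m\ge1} f_{\mathcal O}(m)m^{-s}=\prod_p\zeta_{\mathcal O,p}(s).$$
Throughout, $N=n-1$. With $d$ running over integers, define
$$c_n=\max_{0\le d\le N}\frac{d(N-d)}{N+d},\qquad \alpha_n=\max_{0\le d\le N}\frac{d(N-d)+1}{N+d}.$$
Both are $(3-2\sqrt2)n+O(1)$. The second maximum is attained at a unique integer $d_n$ (Lemma 2.1).

### Previous results

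Let $\mathcal O$ be $\mathbb Z^n$ or the ring of integers of a field of degree $n$.

* Du Sautoy and Grunewald [dSG] showed that $F_{\mathcal O}(X)\sim CX^a(\log X)^{b-1}$ for some $a$ and $b$. Sulca [Su, Theorem E] proved that $a$ depends only on $n$.
* The cubic and quartic cases go back to Datskovsky–Wright [DW] and Nakagawa [Na]; see also Liu [Li].
* Kaplan, Marcinek and Takloo-Bighash [KMT] proved $a=1$ and found $b$ for $n\le5$. For $n\ge6$ they proved $a\le \frac n2-\frac76$.
* Brakenhoff [Br] observed that every subgroup between $\mathbb Z+m^2\mathcal O$ and $\mathbb Z+m\mathcal O$ is a subring. Using this, Isham [Is] proved that $a\ge\alpha_n$ and that the local factors of $\zeta_{\mathbb Z^n}$ have abscissa of convergence at least $c_n$.

See [BS] for a recent account. To my knowledge, $a$ was not known for any $n\ge6$.

### New results

**Theorem A.** *Let $\mathcal O$ be an order of rank $n$.*

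1. *If $n\ge7$, there is $\eta>0$, depending only on $n$, such that*
$$F_{\mathcal O}(X)=C_{\mathcal O}X^{\alpha_n}+O_{\mathcal O}(X^{\alpha_n-\eta}),$$
*where*
$$C_{\mathcal O}=\frac1{d_n(N-d_n)+1}\prod_p\Big(1-\frac1p\Big)\zeta_{\mathcal O,p}(\alpha_n)>0 .$$
2. *If $n=6$, then $F_{\mathcal O}(X)\sim C_{\mathcal O}X(\log X)^r$ with $C_{\mathcal O}>0$. Here $r$ is the number of Galois orbits on the two-element subsets of $\operatorname{Hom}(\mathcal O,\overline{\mathbb Q})$.*

| $n$ | 6 | 7 | 8 | 9 | 10 | 20 |
|---|---|---|---|---|---|---|
| true exponent $\alpha_n$ | 1 | 9/8 | 13/10 | 16/11 | 21/13 | 89/27 |
| previous upper bound | 11/6 | 7/3 | 17/6 | 10/3 | 23/6 | 53/6 |

For $\mathbb Z^6$ the order of growth is $X(\log X)^{15}$, one logarithm more than was expected in [KMT].

**Theorem B.** *For every order $\mathcal O$ of rank $n\ge2$ and every $\varepsilon>0$,*
$$f_{\mathcal O}(m)\ll_{n,\varepsilon}\big(m\,|\operatorname{disc}\mathcal O|^{1/2}\big)^{c_n+\varepsilon}.$$
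*Moreover $\limsup_{m}\log f_{\mathcal O}(m)/\log m=c_n$. For every prime $p$, the abscissa of convergence of $\zeta_{\mathcal O,p}$ is exactly $c_n$.*

These theorems answer Questions 1.3 and 1.5 of [Is]. Since Theorem B is uniform in $\mathcal O$, we can also let the field vary.

**Corollary C.** *Let $M_n(X)$ be the number of isomorphism classes of orders in number fields of degree $n\ge6$ with absolute discriminant at most $X$. There is an absolute constant $\kappa$ such that, for large $X$,*
$$X^{\alpha_n/2}\ll_n M_n(X)\ll_n X^{\alpha_n/2+\kappa(\log n)^2}.$$
*So the exponent of growth is $(\frac32-\sqrt2)n+O((\log n)^2)$.*

We do not obtain an asymptotic formula for $M_n(X)$.

### Method

We parametrize subalgebras by $g$-tuples of generators, that is, by $n$ points in $\mathbb A^g$. Families of subalgebras then correspond to divisorial valuations over $(\mathbb A^g)^n$, and the desired upper bound says that a certain pair is log canonical (§2).

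This can be tested on $S_n$-invariant valuations (§3). For an invariant valuation the $n$ points are in uniform position. Castelnuovo's classical argument (see [ACGH, Chapter III]) then shows that products of elements of the subalgebra span a large module, which limits the deformations of the subalgebra (§4). The resulting bound is sharp for every $n$ (§§5–6). We return to arithmetic by $p$-adic integration (§§7–8).

## 2. The geometric statement

### 2.1. The exponents

Put
$$\Lambda_n(s)=\min_{0\le d\le N}\big(s(N+d)-d(N-d)\big).$$
This function is strictly increasing, with $\Lambda_n(c_n)=0$ and $\Lambda_n(\alpha_n)=1$.

**Lemma 2.1.**

1. *$c_n\le N/5$ and $c_n<\alpha_n<n$.*
2. *$\alpha_2=\alpha_6=1$ and $\alpha_3<\alpha_4<\alpha_5<\cdots$.*
3. *The maximum defining $\alpha_n$ is attained at a unique $d_n$. Hence $\Lambda_n$ is linear of slope $N+d_n$ near $\alpha_n$.*

*Proof.* (1) We have $N(N+d)-5d(N-d)=(N-2d)^2+d^2\ge0$, and $c_n<\alpha_n\le c_n+1/N$.

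(2) The two values are immediate. For $N\ge2$ the maximum is attained at some $d\ge1$. For fixed $d\ge 1$ the quotient equals $d-\frac{2d^2-1}{N+d}$, which increases strictly with $N$.

(3) The maximizers are roots of $d^2-(N-\alpha_n)d+\alpha_nN-1$. This polynomial is nonnegative at the integers of $[0,N]$, so two maximizers would be consecutive, say $d$ and $d+1$. Then $N-\alpha_n=2d+1$ and $\alpha_nN=d(d+1)+1$. The first equation makes $\alpha_nN$ an even integer and the second makes it odd. ∎

### 2.2. Types and valuations

Let $R$ be a discrete valuation ring with uniformizer $t$, and let $B$ be an $R$-algebra that is free of rank $n$. Then $B/R$ is free of rank $N$. So a subalgebra $A\subseteq B$ of finite colength satisfies
$$B/A\cong\bigoplus_{i=1}^N R/t^{e_i}R,\qquad 0\le e_1\le\dots\le e_N.$$
We call $e=(e_1,\dots,e_N)$ the *type* of $A$. We put $e_0=0$ and $|e|=\sum e_i$.

Fix $g\ge n$. Let $V=(\mathbb A^g_{\mathbb C})^n$, with coordinates $x_{li}$ for $1\le l\le g$ and $0\le i\le N$. The group $S_n$ permutes the indices $i$. Put
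$$x_l=(x_{l0},\dots,x_{lN})\in\mathbb C[V]^n.$$
Form the matrix whose rows are the images of all monomials in $x_1,\dots,x_g$ in the free module $\mathbb C[V]^n/\mathbb C[V]\cdot1$. Let $J_r$ be the ideal of its $r\times r$ minors, and put $J=J_N$. These ideals are homogeneous and $S_n$-stable. The zero set of $J$ is the locus where two of the $n$ points coincide. (For points in the plane, the log canonical threshold of this ideal was studied by Scala [Sc].)

For a set $S$ of at least two indices, let $J^S$ and $J_1^S$ be the pullbacks to $V$ of the corresponding ideals on $(\mathbb A^g)^S$.

By a *valuation* we mean $\nu=q\operatorname{ord}_E$, where $q$ is a positive integer and $E$ is a prime divisor on a smooth variety $Y$ with a birational morphism to $V$. Its log discrepancy is
$$a(\nu)=q(1+\operatorname{ord}_EK_{Y/V}).$$
With $R=\mathcal O_{Y,E}$, the subalgebra
$$A_E=R[x_1,\dots,x_g]\subseteq R^n$$
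has finite colength. We define the type $e=e(\nu)$ to be $q$ times the type of $A_E$. Equivalently, $\nu(J_r)=e_1+\dots+e_r$ for all $r$. Finally, put
$$T(\nu)=g|e|-a(\nu).$$
This number plays the role of the dimension of a family of subalgebras of type $e$; see Proposition 7.1.

**Theorem 2.2.** *Let $c_n\le s\le g$. Every valuation $\nu$, of type $e$, satisfies*
$$T(\nu)\le s|e|-\Lambda_n(s)\,e_1 .$$
*If $s>c_n$ and equality holds, then $e_N\le2e_1$.*

We will use a standard fact [KM, §2.3]. An inequality $a(\nu)\ge\sum w_j\nu(\mathfrak a_j)$ holds for all $\nu$ if and only if it holds for the components of the normal crossings divisor on one log resolution of the ideals $\mathfrak a_j$. In that case the pair $(V,\prod\mathfrak a_j^{w_j})$ is called log canonical.

## 3. Reduction to invariant valuations

We use the Kollár–Shokurov connectedness theorem in the following form [KM, Theorem 5.48].

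> Let $\pi:Y\to V$ be a proper birational morphism of complex varieties, with $Y$ smooth and $V$ normal. Let $\Delta$ be a $\mathbb Q$-divisor on $Y$ with simple normal crossings support, such that $\pi_*\Delta$ is effective and $-(K_Y+\Delta)$ is $\pi$-nef. Then the union of the components of $\Delta$ with coefficient at least $1$ is connected in a neighbourhood of every fibre of $\pi$.

The next lemma is an equivariant form of the usual tie-breaking argument. Statements of this kind are known in birational geometry; see for example [Zh]. We prove the version we need.

**Lemma 3.1.** *Let $\mathfrak a_j$ be finitely many nonzero homogeneous $S_n$-stable ideals of $\mathbb C[V]$, and let $w_j\ge0$ be real. Put $w(\nu)=\sum_jw_j\nu(\mathfrak a_j)$. If $a(\nu)\ge w(\nu)$ for every $S_n$-invariant valuation, then the same holds for every valuation.*

*Proof.* By functorial resolution [Ko, Chapter 3], there is an equivariant log resolution $\pi:Y\to V$ of the $\mathfrak a_j$ that is a composite of blow-ups with smooth invariant centres. Let $\sum E_i$ be its normal crossings divisor.

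Blow up the strata of this divisor in order of increasing dimension. Afterwards two distinct components meet only if they come from strata of different dimensions. So we may assume that distinct $E_i$ in the same orbit are disjoint.

Write $a_i=a(\operatorname{ord}_{E_i})$ and $u_i=w(\operatorname{ord}_{E_i})$, and suppose that the conclusion fails. The locus where the pair is not log canonical is the union of the sets $\pi(E_i)$ with $u_i>a_i$. It is nonempty and closed. It is stable under scaling because the ideals are homogeneous, so it contains $0$. Thus some $E_i$ with $u_i>a_i$ meets $\pi^{-1}(0)$.

Put $W=\sum u_iE_i$. Then $-W$ is $\pi$-nef, because each $\mathfrak a_j\mathcal O_Y$ is globally generated. There is an effective invariant exceptional divisor $H$ with $-H$ $\pi$-ample, so $-(W+\varepsilon H)$ is $\pi$-ample for $\varepsilon>0$. Ampleness is an open condition. Hence, arbitrarily close to $W$, there is an invariant $\mathbb Q$-divisor $M=\sum m_iE_i$ such that:

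* all $m_i>0$, and $-M$ is $\pi$-ample;
* the ratios $m_i/a_i$ are different on different orbits.

Among the $E_i$ meeting $\pi^{-1}(0)$, the ratio $m_i/a_i$ takes its maximum $1/\theta$ on exactly one orbit $\Omega$. If $M$ is close enough to $W$, then $u_i>a_i$ on $\Omega$.

Put
$$\Delta=\theta M-K_{Y/V}=\sum(\theta m_i-a_i+1)E_i.$$
Then $\pi_*\Delta\ge0$, and $-(K_Y+\Delta)$ is $\pi$-ample. Over a neighbourhood of $0$, the components with coefficient at least $1$ are exactly the members of $\Omega$. They are pairwise disjoint, and each meets $\pi^{-1}(0)$. By the connectedness theorem, $\Omega$ has only one member. It defines an invariant valuation with $a<w$, a contradiction. ∎

## 4. The bound for invariant valuations

Write $y_+=\max(y,0)$. For a type $e$, define $\hat e_1\le\dots\le\hat e_N$ by
$$\hat e_{2m-1}=2e_m,\qquad \hat e_{2m}=e_m+e_{m+1},$$
and put
$$\Phi(e)=\sum_{i,j=1}^N\big((e_j-e_i)_+-(e_j-\hat e_i)_+\big).$$

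**Proposition 4.1.** *Let $\nu$ be an $S_n$-invariant valuation of type $e$. Then $T(\nu)\le\Phi(e)$. Moreover $\nu(J^S)=e_1+\dots+e_r$ whenever $|S|=r+1$.*

*Proof.* By homogeneity we may take $\nu=\operatorname{ord}_E$. Put $R=\mathcal O_{Y,E}$, $B=R^n$ and $A=A_E$. Write $y(i)$ for the $i$-th coordinate of $y\in B$. Put
$$B_j=\{y\in B:y(j)=0\},\qquad I_j=A\cap B_j.$$
Then $A=R\oplus I_j$ and $B_j/I_j\cong B/A$.

**Step 1: a triangular basis.** After renumbering the coordinates, $B$ has a basis $b_0=1,b_1,\dots,b_N$ such that
$$b_i(i)=1,\qquad b_i(l)=0\ \text{ for }l<i,\qquad A=\bigoplus_{i=0}^N Rt^{e_i}b_i. \tag{4.1}$$
To see this, choose an element of $I_0$ and a coordinate of it with the smallest possible valuation. Call that coordinate $1$, and rescale the element by a unit to write it as $t^{e_1}b_1$. Repeat with $I_0\cap I_1$, and so on.

**Step 2: $T(\nu)$ is bounded by deformations of $A$.** Let $\Theta$ be the $R$-module of $\mathbb C$-derivations $D$ of $R$ with $Dt\in tR$. If $t,z_2,\dots,z_{gn}$ are local coordinates at a general point of $E$, then $\Theta$ has basis $t\partial_t,\partial_{z_2},\dots,\partial_{z_{gn}}$. Let derivations act on $B$ coordinatewise. The determinant of
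$$\iota:\Theta\to B^g,\qquad D\mapsto(Dx_1,\dots,Dx_g),$$
is $t$ times the Jacobian of $Y\to V$. So $\iota$ is injective and its cokernel has length $a(\nu)$.

Let $\Theta_A=\{D\in\Theta:DA\subseteq A\}$. Since $\iota(\Theta_A)\subseteq A^g$, we get
$$g|e|=\operatorname{len}(B^g/A^g)\le a(\nu)+\operatorname{len}(\Theta/\Theta_A).$$
That is,
$$T(\nu)\le\operatorname{len}(\Theta/\Theta_A). \tag{4.2}$$

**Step 3: one coordinate at a time.** Let $\lambda_0,\dots,\lambda_N$ be the basis dual to the $b_i$, and put
$$\Theta_j=\{D\in\Theta:\ \lambda_i(DA)\subseteq t^{e_i}R\ \text{ for all }i\le j\}.$$
Then $\Theta=\Theta_0\supseteq\Theta_1\supseteq\dots\supseteq\Theta_N=\Theta_A$.

Fix $j\ge1$. For $D\in\Theta_{j-1}$, define an $R$-linear map $\varphi_D:B\to R/t^{e_j}R$ by $\varphi_D(b_i)=\lambda_j(Db_i)$. If $y=\sum y_ib_i\in A$, then $y_j\in t^{e_j}R$, and so $Dy_j\in t^{e_j}R$. Therefore
$$\varphi_D(y)=\lambda_j(Dy)\bmod t^{e_j}\qquad\text{for }y\in A.$$
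Since $\varphi_D(1)=0$, we have $D\in\Theta_j$ if and only if $\varphi_D(I_j)=0$.

We claim that $\varphi_D(I_j^2)=0$ for every $D\in\Theta_{j-1}$. Let $L_j=\bigoplus_{i\ge j}Rb_i$. This is the module of vectors whose coordinates $0,\dots,j-1$ vanish. Let $y,z\in I_j$. As $D\in\Theta_{j-1}$, we have $Dz\in A+L_j$. As $y(j)=0$, we have $yL_j\subseteq L_{j+1}$. Hence $y\,Dz\in A+L_{j+1}$, and likewise $z\,Dy\in A+L_{j+1}$. So $\lambda_j(D(yz))\in t^{e_j}R$, which proves the claim.

The $R$-linear map $D\mapsto\varphi_D$ therefore embeds $\Theta_{j-1}/\Theta_j$ in $\operatorname{Hom}_R(Q_j,R/t^{e_j}R)$, where
$$Q_j=(I_j+t^{e_j}B_j)/(I_j^2+t^{e_j}B_j).$$
Write $B_j/I_j^2\cong\bigoplus_i R/t^{m_{ij}}R$ with $m_{1j}\le\dots\le m_{Nj}$. Then
$$\operatorname{len}(\Theta_{j-1}/\Theta_j)\le\operatorname{len}Q_j=\sum_{i=1}^N\big((e_j-e_i)_+-(e_j-m_{ij})_+\big). \tag{4.3}$$

**Step 4: uniform position.** Only this step uses invariance. The action of $S_n$ on $\mathbb C(V)$ preserves $R$. Let $S_n$ act on the ring $B$ by
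$$(\tau y)(\tau i)=\tau(y(i)).$$
This action fixes each $x_l$, so it preserves $A$.

It follows that the colength of the projection of $A$ to $R^S$ depends only on $|S|$. This colength is $\nu(J^S)$. For $S=\{0,\dots,r\}$ it equals $e_1+\dots+e_r$ by (4.1). This proves the second assertion.

Applying permutations to $t^{e_r}b_r$ also gives the following statement.

> $(*)$ Let $1\le r\le N$, let $P$ be a set of $r$ indices, and let $i\notin P$. There is $b\in B$ that vanishes on $P$ and satisfies $b(i)=1$ and $t^{e_r}b\in A$.

Fix $j$, and let $r,r'\ge1$ with $r+r'-1\le N$. Choose a set $P$ of $r+r'-1$ indices different from $j$. For each $i\in P$, divide $P\setminus\{i\}$ into two sets of sizes $r-1$ and $r'-1$, and add $j$ to both. Apply $(*)$ to each set and multiply the two vectors. This gives $v_i\in B_j$ with
$$v_i(i)=1,\qquad v_i=0\text{ on }P\setminus\{i\},\qquad t^{e_r+e_{r'}}v_i\in I_j^2.$$
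The $v_i$ span a direct summand of $B_j$ of rank $r+r'-1$. Hence $m_{r+r'-1,\,j}\le e_r+e_{r'}$.

Taking $r'=r$ or $r'=r+1$ gives $m_{ij}\le\hat e_i$ for all $i$. Now sum (4.3) over $j$ and use (4.2). ∎

## 5. A numerical inequality

Put $k=\lceil N/2\rceil$.

**Proposition 5.1.** *For every type $e$ and every $s\ge c_n$,*
$$\Phi(e)\le s|e|-\Lambda_n(s)e_1-\tfrac12(s-c_n)(e_k-e_1).$$

*Proof.* Write $c=c_n$. For integers $r\ge0$ put
$$U(r)=\max_{x\in\mathbb Z_{\ge0}}x(N-s-r-x).$$
This is nonnegative, nonincreasing in both $r$ and $s$, and zero for $r\ge N-1$. The maximum $U(0)$ is attained at some integer $b\le N/2$, and
$$\Lambda_n(s)=sN-U(0).$$

Put $G(m)=U(0)-(N-m)(m-s)$ for $0\le m<k$, and $G(m)=0$ for $k\le m\le N$. Note that $G\ge0$. For all $0\le m\le N$ and $r\ge0$,
$$(N-m)(m-r-s)\le U(r)-G(m). \tag{5.1}$$
For $m\ge k$ this follows by taking $x=N-m$ in the definition of $U(r)$. For $m<k$ we have $N-m\ge b$, so $U(r)\ge U(0)-rb\ge U(0)-r(N-m)$, which is (5.1).

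For integers $u\ge0$ let
$$\mu(u)=\#\{1\le i\le N:e_i\le u\},\qquad \rho(u)=\#\{1\le i\le N:\hat e_i\le u\}.$$
Since $(e_j-e_i)_+$ counts the $u$ with $e_i\le u<e_j$, and similarly for $\hat e_i$,
$$\Phi(e)-s|e|=\sum_{u\ge0}(N-\mu(u))\,(\mu(u)-\rho(u)-s).$$

For $m<N$, the function $\mu$ takes the value $m$ exactly $e_{m+1}-e_m$ times. The function $\rho$ takes the value $0$ exactly $2e_1$ times. For $1\le m<k$ it takes each of the values $2m-1$ and $2m$ exactly $e_{m+1}-e_m$ times. Its other values are at least $2k-1\ge N-1$, where $U$ vanishes. Also $2U(0)-G(0)=-\Lambda_n(s)$. So (5.1) gives
$$\Phi(e)-s|e|\le-\Lambda_n(s)e_1-\sum_{m=1}^{k-1}\gamma_m(s)\,(e_{m+1}-e_m),$$
where
$$\gamma_m(s)=U(0)-(N-m)(m-s)-U(2m-1)-U(2m).$$

It remains to show that $\gamma_m(s)\ge\frac12(s-c)$ for $1\le m<k$. We may assume $N\ge3$. As a piecewise linear function of $s$, $U(0)$ has slopes at least $-N/2$. Hence $\gamma_m$ has slopes at least $N/2-m\ge\frac12$, and it suffices to prove $\gamma_m(c)\ge0$. From now on $s=c$, so that $U(0)=cN$.

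We first show that
$$U(0)-U(1)\ge2c. \tag{5.2}$$
This says that $x(N-1-x)\le c(N-2+x)$ for all integers $x\ge0$. Only $1\le x\le N-2$ needs proof. If $N\le3x$, then
$$\frac{x(N-1-x)}{N-2+x}\le\frac{x(N-x)}{N+x}\le c.$$
Otherwise $N\ge3x+1\ge2x+2$, and then
$$\frac{x(N-1-x)}{N-2+x}\le\frac{(x+1)(N-1-x)}{N+x+1}\le c.$$
This proves (5.2).

Next, if $x$ attains $U(r+2h)$, then using $x+h$ in the definition of $U(r)$ gives
$$U(r)-U(r+2h)\ge h(N-c-r-h)\qquad(h\in\mathbb Z_{\ge0}). \tag{5.3}$$

If $U(2m-1)=0$, then $\gamma_m(c)=G(m)\ge0$. Otherwise $m<(N-c)/2$. In that case $U(0)=cN$, (5.2) and (5.3) give
$$\begin{aligned}\gamma_m(c)&=[U(0)-U(2m)]+[U(1)-U(2m-1)]+[U(0)-U(1)]-m(N-m+c)\\&\ge m(N-c-m)+(m-1)(N-c-m)+2c-m(N-m+c)\\&=(m-1)(N-3c-m).\end{aligned}$$
Finally $N-3c-m>(N-5c)/2\ge0$ by Lemma 2.1. ∎

## 6. Proof of Theorem 2.2, and the extremal types

*Proof of Theorem 2.2.* Let $S$ run over the sets of $k+1$ indices. Put
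$$K=k\binom n{k+1},\qquad \varepsilon=\frac1K\min\Big(\Lambda_n(s),\frac{s-c_n}2\Big).$$
Then $\varepsilon\ge0$, and $\varepsilon>0$ if $s>c_n$.

For invariant $\nu$, Proposition 4.1 gives $\sum_S(\nu(J^S)-ke_1)\le K(e_k-e_1)$. So Propositions 4.1 and 5.1 give
$$T(\nu)+\Lambda_n(s)e_1+\varepsilon\sum_S\big(\nu(J^S)-ke_1\big)\le s|e|. \tag{6.1}$$
We can rewrite (6.1) as
$$a(\nu)\ge(g-s)\,\nu(J)+(\Lambda_n(s)-\varepsilon K)\,\nu(J_1)+\varepsilon\,\nu\Big(\prod_SJ^S\Big).$$
The three ideals are homogeneous and $S_n$-stable, and the three coefficients are nonnegative. By Lemma 3.1, inequality (6.1) holds for every valuation.

Now let $\nu=\operatorname{ord}_E$ be arbitrary. The projection of $A_E$ to $R^S$ lies in $R+t^{e_1}R^S$, which has colength $ke_1$. So each term of the sum in (6.1) is nonnegative. This proves the inequality of the theorem.

Suppose that $s>c_n$ and equality holds. Then each of these projections equals $R+t^{e_1}R^S$. Given an index $i$, cover the other $N$ indices by two sets of size $k$. For each of the two sets, $A_E$ has an element that vanishes on it and has $i$-th coordinate $t^{e_1}$. The product of these two elements is $t^{2e_1}$ times the $i$-th standard basis vector. Thus $t^{2e_1}R^n\subseteq A_E$, that is, $e_N\le2e_1$. ∎

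Let $e^*$ be the type with $N-d_n$ entries equal to $1$ and $d_n$ entries equal to $2$.

**Corollary 6.1.** *Let $n\ge6$, and let $\nu$ be a valuation of type $e\ne0$. Then*
$$T(\nu)\le\alpha_n|e|-1.$$
*If equality holds, then either $e=e^*$, or $n=6$ and $|e|=1$.*

*Proof.* By homogeneity it suffices to treat $\nu=\operatorname{ord}_E$. Call two indices $i,j$ equivalent if $x_{li}\equiv x_{lj}\pmod t$ for all $l$. By the Chinese remainder theorem, $A_E$ is the product of its projections to the equivalence classes. Let $P$ run over the classes with at least two elements. Then
$$|e|=\sum_P\nu(J^P),\qquad \nu(J_1^P)\ge1.$$
There is at least one such class, since $e\neq0$.

By Lemma 2.1, for $2\le m\le n$ we have $c_m<\alpha_m\le\alpha_n<g$. So $\Lambda_m(\alpha_n)\ge1$, with equality only if $m=n$, or if $m=2$ and $n=6$.

Apply Theorem 2.2 with $s=\alpha_n$ to each factor $(\mathbb A^g)^P$ of $V$. A product of log canonical pairs is log canonical, as one sees on the product of their log resolutions. Hence
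$$a(\nu)\ge\sum_P\Big((g-\alpha_n)\nu(J^P)+\Lambda_{|P|}(\alpha_n)\,\nu(J_1^P)\Big)\ge(g-\alpha_n)|e|+1 .$$
This is the stated inequality.

Suppose that equality holds. Then there is only one class $P$, and $\nu(J_1^P)=\Lambda_{|P|}(\alpha_n)=1$. If $|P|=2$, then $n=6$, and $|e|=1$ because $J^P=J_1^P$.

Otherwise $|P|=n$ and $e_1=1$. The function $s\mapsto s|e|-\Lambda_n(s)-T(\nu)$ is nonnegative on $[c_n,g]$ and vanishes at the interior point $\alpha_n$. By Lemma 2.1(3), $|e|=N+d_n$. The equality case of Theorem 2.2 gives $e_N\le2$. Hence $e=e^*$. ∎

## 7. From valuations to $p$-adic subrings

We use the standard evaluation of $p$-adic integrals on a resolution, due to Igusa and Denef; see [De, §§2–3]. We also use one elementary remark. If $A$ is a $\mathbb Z_p$-algebra that is free of rank $n\le g$, then the tuples in $A^g$ whose first $n$ entries form a basis have relative measure
$$\prod_{i=1}^n(1-p^{-i})>\tfrac14. \tag{7.1}$$
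Every such tuple generates $A$.

Take $g=n$, and let $T(e)$ be the maximum of $T(\nu)$ over the valuations of type $e$, or $-\infty$ if there are none. The maximum exists because the $T(\nu)$ are integers and, by Theorem 2.2,
$$T(e)\le c_n|e|. \tag{7.2}$$

**Proposition 7.1.** *Let $\mathcal O$ be an order of rank $n$. There is a constant $C$ such that, for all but finitely many $p$ and all types $e\ne0$, the ring $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$ has at most $C|e|^Cp^{T(e)}$ subrings of type $e$.*

*Proof.* Let $V_{\mathcal O}\cong\mathbb A^{gn}_{\mathbb Z}$ be the scheme of $g$-tuples of elements of $\mathcal O$. The construction of §2.2, applied to the free module $\mathcal O/\mathbb Z$, defines ideals $J_r$ on $V_{\mathcal O}$. An isomorphism $\mathcal O\otimes\mathbb C\cong\mathbb C^n$ identifies them with the earlier ones. A tuple $x\in\mathcal O_p^g$ generates a subring of type $e$ exactly when $v_p(J_r(x))=e_1+\dots+e_r$ for all $r$. By (7.1), it suffices to show that the set of these tuples has Haar measure $O(|e|^Cp^{T(e)-g|e|})$.

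Choose a log resolution $Y$ of $J_1\cdots J_N$ over $\mathbb Q$ that is an isomorphism outside the zero set of $J$. Let $E_i$ be the components of the zero divisor of $J$ on $Y$, with log discrepancies $a_i$. For almost all $p$ this resolution has good reduction.

For such $p$, let $y\in Y(\mathbb F_p)$ lie on exactly the $E_i$ with $i\in I$. Its residue disc has coordinates $z\in(p\mathbb Z_p)^{gn}$ in which
$$v_p(J_r)=\sum_{i\in I}v_p(z_i)\operatorname{ord}_{E_i}(J_r),$$
and in which Haar measure pulls back to $\prod_{i\in I}|z_i|_p^{a_i-1}|dz|$. For a given $I$ there are $O(p^{gn-|I|})$ such points $y$. After excluding finitely many more primes, there are none unless $\bigcap_{i\in I}E_i$ is nonempty over $\mathbb C$.

Fix $I\neq\emptyset$ and integers $m_i\ge1$ for $i\in I$. The parts of these discs on which $v_p(z_i)=m_i$ for all $i\in I$ have total measure $O(p^{-\sum m_ia_i})$. All their points give subrings of one type $e$.

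Let $\nu$ be the monomial valuation with weights $m_i$ along a complex component of $\bigcap_{i\in I}E_i$. It is a valuation in the sense of §2.2, it has the same type $e$, and $a(\nu)=\sum m_ia_i$. So the measure above is $O(p^{T(e)-g|e|})$. Finally $m_i\le|e|$, so each type $e$ arises from $O(|e|^{gn})$ choices of $I$ and $(m_i)$. ∎

The next estimate covers all primes, including the ramified ones, and is uniform in the algebra.

**Proposition 7.2.** *Let $s>c_n$. There is a constant $C(n,s)$ such that, for every prime $p$ and every étale $\mathbb Q_p$-algebra $L$ of degree $n$,*
$$\sum_A|\operatorname{disc}A|_p^{s/2}\le C(n,s),$$
*where $A$ runs over the $\mathbb Z_p$-orders of $L$.*

*Proof.* We may assume $s\le n$. Take $g=2n$, and let $Z=\operatorname{Spec}\mathbb Z[x_{li}]^{S_n}$. Let $\mathfrak b$ be the ideal on $Z$ generated by the discriminants of all tuples $(1,u_1,\dots,u_N)$ of monomials in $x_1,\dots,x_g$. These are the squares of the generators of $J$, so $\nu(\mathfrak b)=2\nu(J)$ for every valuation $\nu$.

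Let $Z^\circ\subset Z_{\mathbb Q}$ be the complement of the zero set of $\mathfrak b$. It is smooth, and the quotient map is étale over it. Since $g$ is even, the form $\bigwedge dx_{li}$ is invariant. It descends to a nowhere vanishing top form $\omega$ on $Z^\circ$. Put
$$\mathcal I_p=\int_{Z(\mathbb Z_p)\cap Z^\circ(\mathbb Q_p)}|\mathfrak b|_p^{(s-g)/2}\,|\omega| .$$

We first show that $\sup_p\mathcal I_p<\infty$. Choose a log resolution $Y\to Z_{\mathbb Q}$ of $\mathfrak b$ that is an isomorphism over $Z^\circ$. For a component $F_i$ of the zero divisor of $\mathfrak b$, put
$$\kappa_i=1+\operatorname{ord}_{F_i}(\omega)-\tfrac{g-s}2\operatorname{ord}_{F_i}(\mathfrak b).$$
Let $E$ be a divisor over $V$ lying above a complex component of $F_i$, with ramification index $\rho$. The Riemann–Hurwitz formula gives $a(\operatorname{ord}_E)=\rho(1+\operatorname{ord}_{F_i}\omega)$. So Theorem 2.2, applied at $c_n$, gives
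$$\rho\kappa_i=a(\operatorname{ord}_E)-(g-s)\operatorname{ord}_E(J)\ge(s-c_n)\operatorname{ord}_E(J)>0 .$$

The preimage of $Z(\mathbb Z_p)$ in $Y(\mathbb Q_p)$ is compact. On it the integrand is locally a constant times $\prod|z_i|_p^{\kappa_i-1}|dz|$. Hence $\mathcal I_p$ is finite for every $p$. At the primes of good reduction, summing over residue discs as in Proposition 7.1 gives
$$\mathcal I_p\ll\sum_I\ \prod_{i\in I}\ \sum_{m\ge1}p^{-m\kappa_i}\ll1 .$$
So $\mathcal I_p$ is bounded in terms of $n$ and $s$.

Now let $\tau_0,\dots,\tau_N$ be the $\mathbb Q_p$-algebra maps $L\to\overline{\mathbb Q}_p$. Send $x\in L^g$ to the image of $(\tau_ix_l)$ in $Z$. This point is $\mathbb Q_p$-rational, and it is integral if $x$ is. On the tuples that generate $L$, the map is a local analytic isomorphism to $Z^\circ(\mathbb Q_p)$, with fibres of size at most $n!$.

The measure $|\omega|$ pulls back to the Haar measure on $L^g$ that gives $A^g$ the volume $|\operatorname{disc}A|_p^{g/2}$, for every order $A$. If $x$ generates $A$, then $|\mathfrak b(x)|_p=|\operatorname{disc}A|_p$. So (7.1) gives
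$$\frac14\sum_A|\operatorname{disc}A|_p^{s/2}\le n!\,\mathcal I_p .\qquad ∎$$

## 8. Proofs of the main theorems

### Proof of Theorem B

A subring of index $m$ has absolute discriminant $D=m^2|\operatorname{disc}\mathcal O|$. It is determined by its completions at the primes dividing $D$. For $s>c_n$, Proposition 7.2 gives
$$f_{\mathcal O}(m)\le\prod_{p\mid D}C(n,s)\,p^{v_p(D)s/2}\ll_{n,s,\varepsilon}D^{s/2+\varepsilon}.$$
This proves the upper bound. It also shows that every $\zeta_{\mathcal O,p}$ converges for $s>c_n$.

For the lower bound we use Brakenhoff's subrings. Every subgroup between $\mathbb Z+p^{2u}\mathcal O$ and $\mathbb Z+p^u\mathcal O$ is a subring, and the quotient of these two groups is $(\mathbb Z/p^u)^N$. The graphs of homomorphisms $(\mathbb Z/p^u)^{N-d}\to(\mathbb Z/p^u)^d$ show that
$$f_{\mathcal O}(p^{u(N+d)})\ge p^{ud(N-d)}.$$
Choosing $d$ to attain $c_n$ proves the remaining assertions. ∎

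### Proof of Theorem A

Write $\alpha=\alpha_n$, $\ell=N+d_n$ and $h=d_n(N-d_n)$, so that $\alpha=(h+1)/\ell$.

Call a nonzero type *ordinary* if it is not one of the equality cases listed in Corollary 6.1. For an ordinary type, $(T(e)+1)/|e|$ is less than $\alpha$. By (7.2) it is also at most $c_n+1/|e|$, so it exceeds $(c_n+\alpha)/2$ for only finitely many types. Hence there is $\eta$, depending only on $n$, with
$$0<\eta<\frac1{3\ell},\qquad \sigma:=\alpha-\eta>c_n,$$
such that
$$T(e)+1\le(\alpha-2\eta)|e|\qquad\text{for all ordinary }e.$$

For a Dirichlet series put $\|\sum a_mm^{-s}\|=\sum|a_m|m^{-\sigma}$. This norm is submultiplicative. By Theorem B, each $\zeta_{\mathcal O,p}$ has finite norm. By Proposition 7.1, for almost all $p$ the contribution of the ordinary types to $\zeta_{\mathcal O,p}$ has norm at most
$$C\sum_{e\ne0}|e|^Cp^{-1-\eta|e|}=O(p^{-1-\eta}).$$

The subrings of $\mathcal O_p$ of type $e^*$ correspond to the subspaces of codimension $d_n$ in
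$$(\mathbb Z_p+p\mathcal O_p)/(\mathbb Z_p+p^2\mathcal O_p)\cong\mathbb F_p^N.$$
There are $p^h+O(p^{h-1})$ of them. Note that $\|p^{h-\ell s}\|=p^{-1+\ell\eta}\le p^{-2/3}$.

**The case $n\ge7$.** These estimates give
$$\big\|(1-p^{h-\ell s})\,\zeta_{\mathcal O,p}(s)-1\big\|=O(p^{-1-\eta}).$$
Therefore $\zeta_{\mathcal O}(s)=\zeta(\ell s-h)H(s)$, where $H(s)=\sum H_mm^{-s}$ has finite norm and
$$H(\alpha)=\prod_p(1-p^{-1})\zeta_{\mathcal O,p}(\alpha)>0 .$$
For all real $Y>0$,
$$\sum_{u\ge1,\ u^\ell\le Y}u^h=\frac{Y^\alpha}{h+1}+O(Y^\sigma).$$
Hence
$$F_{\mathcal O}(X)=\sum_{m\ge1}H_m\sum_{u^\ell\le X/m}u^h=\frac{H(\alpha)}{h+1}X^\alpha+O(X^{\sigma}).$$

**The case $n=6$.** Here $\alpha=1$, $\ell=7$ and $h=6$, and we must also count the subrings of index $p$. For $p\nmid\operatorname{disc}\mathcal O$, they correspond to the subalgebras of codimension one in the étale algebra $\mathcal O/p\mathcal O$. By Galois theory, these correspond to the Frobenius-stable partitions of its six geometric points into five blocks, that is, to the Frobenius-stable two-element subsets.

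Let $K_1,\dots,K_r$ be the number fields attached to the Galois orbits on the two-element subsets of $\operatorname{Hom}(\mathcal O,\overline{\mathbb Q})$. For almost all $p$, the number $f_{\mathcal O}(p)$ is then the coefficient of $p^{-s}$ in the product of their Dedekind zeta functions. The same estimates as before give
$$\zeta_{\mathcal O}(s)=\zeta(7s-6)\,H(s)\prod_{i=1}^r\zeta_{K_i}(s),$$
where $H$ has finite norm and $H(1)>0$.

So $\zeta_{\mathcal O}$ continues meromorphically to $\operatorname{Re}s>1-\eta$. Its only pole there is at $s=1$, and has order $r+1$. Its coefficients are nonnegative, so the Ikehara–Delange theorem [Dl] gives $F_{\mathcal O}(X)\sim C_{\mathcal O}X(\log X)^r$ with $C_{\mathcal O}>0$. ∎

### Proof of Corollary C

Fix one field of degree $n$. At most $n$ of its orders lie in any one isomorphism class, so Theorem A gives the lower bound.

For the upper bound, an order of absolute discriminant at most $X$ has index at most $X^{1/2}$ in the maximal order. By Theorem B, each field of degree $n$ therefore contains $O_{n,\varepsilon}(X^{(c_n+1)/2+\varepsilon})$ such orders. Lemke Oliver and Thorne [LT] proved that there are $O_n(X^{\kappa_0(\log n)^2})$ fields of degree $n\ge 6$ with absolute discriminant at most $X$, where $\kappa_0$ is an absolute constant. Multiplying the two bounds proves the corollary. ∎

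## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[Br] J. Brakenhoff, *Counting problems for number rings*, thesis, Leiden University, 2009.

[BS] A. Blas Pereda, D. Sulca, *Counting subalgebras of $\mathfrak o^n$*, arXiv:2603.17286.

[De] J. Denef, *On the degree of Igusa's local zeta function*, Amer. J. Math. 109 (1987).

[Dl] H. Delange, *Généralisation du théorème de Ikehara*, Ann. Sci. École Norm. Sup. 71 (1954).

[dSG] M. du Sautoy, F. Grunewald, *Analytic properties of zeta functions and subgroup growth*, Ann. of Math. 152 (2000).

[DW] B. Datskovsky, D. Wright, *Density of discriminants of cubic extensions*, J. Reine Angew. Math. 386 (1988).

[Is] K. Isham, *Lower bounds for the number of subrings in $\mathbb Z^n$*, J. Number Theory 234 (2022); arXiv:2010.09123.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

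[KMT] N. Kaplan, J. Marcinek, R. Takloo-Bighash, *Distribution of orders in number fields*, Res. Math. Sci. 2 (2015); arXiv:1408.1374.

[Ko] J. Kollár, *Lectures on Resolution of Singularities*, Princeton University Press, 2007.

[Li] R. Liu, *Counting subrings of $\mathbb Z^n$ of index $k$*, J. Combin. Theory Ser. A 114 (2007).

[LT] R. Lemke Oliver, F. Thorne, *Upper bounds on number fields of given degree and bounded discriminant*, Duke Math. J. 171 (2022).

[Na] J. Nakagawa, *Orders of a quartic field*, Mem. Amer. Math. Soc. 122 (1996).

[PP] G. Picavet, M. Picavet-L'Hermitte, *FIP and FCP products of ring morphisms*, arXiv preprint, December 2013.

[Sc] L. Scala, *Singularities of the isospectral Hilbert scheme*, arXiv:1510.03071.

[Su] D. Sulca, *On the degree of polynomial subgroup growth of nilpotent groups*, Math. Z. 303 (2023).

[Zh] Z. Zhuang, *Optimal destabilizing centers and equivariant K-stability*, Invent. Math. 226 (2021); arXiv:2004.09413.
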